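\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\K}{\mathbf K}
\newcommand{\M}{\mathrm M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Maximal multilinear operators up to the rank conditions]
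{Maximal multilinear operators\\ up to the rank conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the maximal multilinear averages attached to a real matrix are
bounded whenever the reciprocals of the input exponents satisfy the strict rank
inequalities of the extended matrix. This enlarges the range of Demeter, Tao and
Thiele, and for almost every matrix the new range is optimal up to its boundary.
In particular, the bilinear maximal function maps $L^{p_1}\times L^{p_2}$ to
$L^q$, $1/q=1/p_1+1/p_2$, for all $p_1,p_2>1$, so that Lacey's restriction
$q>2/3$ is removed. It follows that Bourgain's double recurrence theorem holds
for all $p_1,p_2>1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $n\ge2$ and $m\ge1$, and a real matrix $A$ with rows
$a_1,\dots,a_{n-1}\in\R^m$. For Borel functions $f_1,\dots,f_{n-1}$ on $\R$ and
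$r>0$, form the averages
\[
T_{A,r}(f_1,\dots,f_{n-1})(x):=\frac1{(2r)^m}\int_{[-r,r]^m}
\prod_{i=1}^{n-1}f_i(x+a_i\cdot t)\,dt,
\]
and let $T_A^*(f_1,\dots,f_{n-1}):=\sup_{r>0}T_{A,r}(|f_1|,\dots,|f_{n-1}|)$.
We ask for which exponents one has
\begin{equation}\label{bound}
\|T_A^*(f_1,\dots,f_{n-1})\|_q\le C\prod_{i=1}^{n-1}\|f_i\|_{p_i},
\qquad \frac1q=\sum_{i=1}^{n-1}\frac1{p_i}.
\end{equation}

When $A$ has integer entries, this question governs the ergodic averages
\begin{equation}\label{ergodic}
\frac1{N^m}\sum_{l\in\{1,\dots,N\}^m}\ \prod_{i=1}^{n-1}f_i(S^{a_i\cdot l}x),
\end{equation}
where $S$ is an invertible measure-preserving transformation of a probability
space $X$. Indeed, by the correspondence principle in the appendix of
\cite{DTT}, the bound \eqref{bound} with $1<p_i\le\infty$ implies the same bound
on $X$ for the supremum over $N$ of the moduli of \eqref{ergodic}. Almost
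everywhere convergence for bounded functions, where it is known, then extends to
$f_i\in L^{p_i}(X)$.

We first review three families of examples.

\subsection{Bilinear averages}
For $n=3$, $m=1$ and distinct non-zero $a_1,a_2$ one obtains the bilinear maximal
function
\begin{equation}\label{bilinear}
\sup_{r>0}\frac1{2r}\int_{-r}^r|f_1(x+a_1t)f_2(x+a_2t)|\,dt.
\end{equation}
H\"older's inequality gives \eqref{bound} for $q>1$. Lacey \cite{La} proved it
for $p_1,p_2>1$ and $q>2/3$ by time-frequency analysis. Whether one can go on to
$q>1/2$ is asked in \cite[Section 1.2]{DTT}, and to our knowledge \eqref{bound}
was not known for any $q\le2/3$.

The exponent $2/3$ is a real barrier for the time-frequency model sums
\cite{La}. For the bilinear Hilbert transform, weak $L^{2/3}$ bounds were
recently obtained by Di Plinio \cite{DP} and Hu \cite{Hu}, and they are optimal
for the class of multipliers treated in \cite{DP}. At $p_1=p_2=1$ there are
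counterexamples. Assani and Buczolich \cite{AB} showed that the ergodic averages
can diverge, and Alves and Grafakos \cite{AG} showed that \eqref{bilinear} is not
of restricted weak type $(1,1,1/2)$. For bounded functions, the ergodic averages
converge almost everywhere by Bourgain's theorem \cite{Bo}.

\subsection{Furstenberg averages}
Let $m=1$, and let $a_1,\dots,a_{n-1}$ be distinct and non-zero; Furstenberg's
averages are the case $a_i=i$. Lacey's theorem and interpolation give
\eqref{bound} for $p_i>1$ and $\sum 1/p_i<3/2$. With three functions in the same
space $L^p$, this means $p>2$. Christ \cite{Ch} found that below $p=3/2$ even the
single average $T_{A,1}$ is sensitive to arithmetic. It is unbounded when the
slopes are irrationally related, while for rational slopes it remains bounded a
little below $3/2$. Demeter \cite{De} proved divergence for the slopes $1,2,3$
when $p$ is close to $1$.

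\subsection{Averages along cubes}
Here the rows of $A$ are the $2^m-1$ non-zero vectors of $\{0,1\}^m$. Assani
\cite{As} proved that \eqref{ergodic} converges almost everywhere for bounded
functions. For squares ($m=2$), Demeter, Tao and Thiele \cite{DTT} obtained
\eqref{bound} when $p_i>1$ and $1/p_1+1/p_2+1/p_3<5/2$. For $m\ge3$ the averages
can diverge on $L^p$ when $p<(2^{m-1}+1)/(m+1)$, see \cite{De}.

\subsection{Main results}
For $I\subset\{1,\dots,n-1\}$ put
\[
\rho(I):=\dim\operatorname{span}\{(a_i,1):i\in I\},
\]
and call $I$ \emph{independent} if $\rho(I)=|I|$. The vectors $(a_i,1)$, together
with $(0,1)$, are the rows of the extended matrix $\mathbb E(A)$ of \cite{DTT}.

The main theorem of \cite{DTT} gives \eqref{bound} when, for some
$0<\eps<1/4$, the tuple $(1/p_i)$ is a convex combination of vectors of the
following kind. The support is independent; the non-zero coordinates equal
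$1-\eps$, except that one of them may equal $1/2+\eps$; and the rows $a_i$ with
coordinate $1-\eps$ are linearly independent in $\R^m$. We show that $1/2+\eps$
may be replaced by $1-\eps$. The resulting range has a simple description.

\begin{theorem}\label{main}
Let $A$ be any real matrix as above, and let $1<p_1,\dots,p_{n-1}\le\infty$
satisfy
\begin{equation}\label{rank}
\sum_{i\in I}\frac1{p_i}<\rho(I)
\qquad\text{for every non-empty } I\subset\{1,\dots,n-1\}.
\end{equation}
Then \eqref{bound} holds.
\end{theorem}

Theorem \ref{main} comes from an estimate at the $L^1$ endpoint with only a
logarithmic loss.

\begin{theorem}\label{endpoint}
Let $I$ be an independent set with $d\ge1$ elements. Then for all
$f_1,\dots,f_{n-1}:\R\to[0,1]$ and $0<\lambda<1$,
\[
\lambda\,\big|\{T_A^*(f_1,\dots,f_{n-1})>\lambda\}\big|^d
\le C_A\Big(\log\frac2\lambda\Big)^{5(d-1)}\prod_{i\in I}\|f_i\|_1 .
\]
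\end{theorem}

By \cite{AG}, the logarithmic factor cannot be deleted for the operator
\eqref{bilinear}. We do not claim that its power is optimal. The range
\eqref{rank}, however, is in general the right one.

\begin{theorem}\label{sharp}
Let $\K\subset\R$ be the field generated by the coordinates of the differences
$a_i-a_1$, and suppose that $a_1\notin\K^m$. If \eqref{bound} holds, even with
$T_{A,1}$ in place of $T_A^*$, then $\sum_{i\in I}1/p_i\le\rho(I)$ for every $I$.
\end{theorem}

Since $\K$ is countable, the hypothesis holds for almost every $A$. It can also
be achieved for any given matrix by adding one vector to all the rows, which does
not change $\rho$. Thus, apart from its boundary, \eqref{rank} is the weakest
sufficient condition that depends only on $\rho$.

When all the rows are independent the answer is complete.

\begin{corollary}\label{full}
Suppose that $\{1,\dots,n-1\}$ is independent and that no $a_i$ is zero. Let
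$1\le p_i\le\infty$. Then \eqref{bound} holds if and only if $p_i>1$ for all $i$.
This applies to the bilinear maximal function \eqref{bilinear} and to the
averages along squares.
\end{corollary}

\begin{proof}
Sufficiency is a case of Theorem \ref{main}. If, say, $p_1=1$, take
$f_1=1_{[-1,1]}$ and $f_i(y)=(1+|y|)^{-1/p_i}1_{|y|\le R}$ for $i>1$. For a small
$c>0$, the maximal function is at least $c|x|^{-1/q}$ when $1\le|x|\le cR$. The
left side of \eqref{bound} is then at least a constant times $(\log R)^{1/q}$,
and the right side is $O((\log R)^{1/q-1})$.
\end{proof}

\begin{example}
Let $\rank^*(\mathbb E(A))$ be the largest $k\le n$ such that any $k$ rows of
$\mathbb E(A)$ are linearly independent. Since
$\rho(I)\ge\min(|I|,\rank^*(\mathbb E(A)))$, we obtain \eqref{bound} for $p_i>1$
and $\sum1/p_i<\rank^*(\mathbb E(A))$. The corresponding threshold in
\cite[Corollary 1.2]{DTT} is smaller by $1/2$.
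\end{example}

\begin{example}
For $m=1$ and distinct slopes, \eqref{rank} reads $p_i>1$ and $\sum1/p_i<2$. In
particular, the trilinear maximal function is bounded on
$L^p\times L^p\times L^p$ for all $p>3/2$.
\end{example}

\begin{corollary}\label{convergence}
The averages \eqref{ergodic} converge almost everywhere for all
$f_i\in L^{p_i}(X)$ in each of the following cases:
\begin{itemize}
\item[(i)] bilinear averages with distinct non-zero integers $a_1,a_2$, when
$p_1,p_2>1$;
\item[(ii)] averages along cubes of dimension $m\ge2$, when
$p_i>(2^m-1)/(m+1)$ for all $i$.
\end{itemize}
For squares, the condition in {\rm(ii)} is just $p_1,p_2,p_3>1$.
\end{corollary}

\begin{proof}
In view of \cite{Bo}, \cite{As} and the correspondence principle, we need only
check \eqref{rank} in case (ii). An affine subspace of dimension $k$ contains at
most $2^k$ points of $\{0,1\}^m$. So if $\rho(I)\le m$, then
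$|I|/\rho(I)\le2^{m-1}/m\le(2^m-1)/(m+1)$. If $\rho(I)=m+1$, we use
$|I|\le2^m-1$ instead.
\end{proof}

\begin{remark}
Theorem \ref{sharp} does not apply to integer matrices, and we do not determine
the optimal range for Furstenberg's averages with $n\ge4$ or for cubes with
$m\ge3$. Christ's results show that arithmetic enters that problem already at a
single scale. We also leave open the boundary of \eqref{rank} for general $A$.
The proof uses positivity, and gives no new bound for the bilinear Hilbert
transform.
\end{remark}

The argument uses neither wave packets nor Lacey's theorem. In Sections
\ref{interp-sec} and \ref{dyadic-sec} we reduce Theorems \ref{main} and
\ref{endpoint} to one estimate for a dyadic bilinear operator. Section
\ref{overview-sec} splits that estimate into two propositions and describes the
sources of the ideas. The first proposition is a bound which loses a power of the
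logarithm of the number of scales; it is proved in Sections \ref{test-sec} and
\ref{moment-sec}. The second allows one to discard all but a controlled number of
scales; it is proved in Sections \ref{depth-sec} and \ref{uniform-sec}. Theorem
\ref{sharp} is proved in the Appendix (Section \ref{sharp-sec}).

\section{Reduction to independent rows}\label{interp-sec}

We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $A$, on the
exponents $p_i$, and on the slopes $\alpha,\beta$ introduced below. The mean of
$F$ over an interval $Q$ is $\av FQ$, and $cQ$ is the concentric interval of
length $c|Q|$. The uncentered Hardy--Littlewood maximal operator is $\M$, and
$e_\xi(v):=e^{2\pi\sqrt{-1}\xi v}$. The symbol $\subset$ allows equality.

We use Edmonds' description of the matroid polytope \cite{Ed}: the set
\[
\Big\{x\in[0,\infty)^{n-1}:\ \sum_{i\in I}x_i\le\rho(I)\text{ for all }I\Big\}
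\]
is the convex hull of the indicator vectors of the independent sets, the empty
set included. The rest of this section is a form of multilinear Marcinkiewicz
interpolation (compare \cite{Ja}).

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{endpoint}]
A function with $p_i=\infty$ can be bounded by its norm and its row deleted. So
we may assume that all $p_i$ are finite.

Let $E_i$ be sets of finite measure, let $0<\lambda<1$, and put
$G:=\{T_A^*(1_{E_1},\dots,1_{E_{n-1}})>\lambda\}$. Suppose $|G|>0$. Theorem
\ref{endpoint} shows that $|G|<\infty$ and that
\[
\lambda^{1+\eps}\le C_\eps\prod_{i\in I}\frac{|E_i|}{|G|}
\]
for all $\eps>0$ and all independent $I$. Let $x'$ have positive coordinates,
with $\sum_{i\in I}x_i'<\rho(I)$ for all non-empty $I$. For small $\eps$ the
point $(1+\eps)x'$ lies in the polytope. Taking a geometric mean of the last
inequalities, we get
\begin{equation}\label{rwt}
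\lambda|G|^{s'}\le C_{x'}\prod_i|E_i|^{x_i'},\qquad s':=\sum_ix_i'.
\end{equation}
This also holds when $|G|=0$, and hence for $\lambda\ge1$.

Now let $f_i\ge0$ and $\|f_i\|_{p_i}=1$. Put $x_i:=1/p_i$,
$E_{i,k}:=\{2^k<f_i^{p_i}\le2^{k+1}\}$ and $\mu_{i,k}:=2^k|E_{i,k}|$, so that
$\sum_k\mu_{i,k}\le1$. Fix a small $\eta>0$. For $j\in\Z$ and $l\in\Z^{n-1}$,
write $|l|:=\sum|l_i|$ and
\[
G_{j,l}:=\big\{T_A^*(1_{E_{1,j+l_1}},\dots,1_{E_{n-1,j+l_{n-1}}})
>2^{-l\cdot x-\eta|l|}\big\}.
\]
Outside $\bigcup_lG_{j,l}$, sublinearity gives
$T_A^*(f_1,\dots,f_{n-1})\lesssim2^{j/q}\sum_l2^{-\eta|l|}\lesssim2^{j/q}$ almost
everywhere. If $\eta$ is small enough, \eqref{rwt} applies to each of the
finitely many points $x'$ given by $x_i'=x_i+2\eta\operatorname{sgn}(l_i)$. It
yields
\[
(2^j|G_{j,l}|)^{s'}\lesssim2^{-\eta|l|}\prod_i\mu_{i,j+l_i}^{x_i'},
\qquad\text{so}\qquad
2^j|G_{j,l}|\lesssim2^{-\eta|l|/n}\sum_i\mu_{i,j+l_i}.
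\]
Therefore
$\|T_A^*(f_1,\dots,f_{n-1})\|_q^q\lesssim\sum_{j,l}2^j|G_{j,l}|\lesssim1$.
\end{proof}

\section{Reduction to a dyadic bilinear operator}\label{dyadic-sec}

We use the three dyadic grids
$\{2^k([0,1)+l+(-1)^k\iota/3):k,l\in\Z\}$, $\iota\in\{-1,0,1\}$. Every bounded
interval lies in an interval of comparable length from one of them. A
\emph{collection} will mean a finite subset $\cQ$ of a single grid, and
$\Omega(\cQ)$ denotes the union of its intervals.

Let $\alpha,\beta$ be non-zero reals with $\alpha+\beta=1$. Define
\[
B_Q(f,g)(w):=\frac{1_Q(w)}{|Q|}\int_Qf(\alpha v+\beta w)g(v)\,dv,
\qquad B_\cQ(f,g):=\max_{Q\in\cQ}|B_Q(f,g)|.
\]
Here and below an empty maximum is zero. With $\kappa:=|\alpha|+|\beta|\ge1$, we
have $\alpha v+\beta w\in\kappa Q$ for $v,w\in Q$ (we take $\kappa Q$ closed).

\begin{theorem}[Dyadic reduction]\label{dyadic}
Let $\cQ$ be a collection, let $f,g:\R\to[0,1]$, and let $0<\delta\le1$. Suppose
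that $\av gQ\le\delta$ for all $Q\in\cQ$. Then for every $L\ge1$,
\[
\int B_\cQ(f,g)\lesssim\delta L^5\int f+e^{-L}|\Omega(\cQ)|.
\]
\end{theorem}

The output $B_\cQ(f,g)$ again takes values in $[0,1]$, so this estimate can be
iterated. That is why the bilinear case suffices.

\begin{proof}[Proof of Theorem \ref{endpoint} assuming Theorem \ref{dyadic}]
We bound the functions with $i\notin I$ by $1$ and delete their rows, so that
$I=\{1,\dots,d\}$ and $d=n-1$. Let $G$ be a subset of the level set with
$0<|G|<\infty$. It suffices to prove the stated bound for $|G|$. We may assume
that $\min_j\|f_j\|_1\le|G|$, since otherwise the bound is trivial. Put
$\delta_j:=\min(1,C\|f_j\|_1/|G|)$. For large $C$, the set
\[
G':=\{x\in G:\ \M f_j(x)\le\delta_j\text{ for all }j\}
\]
has measure at least $|G|/2$.

Let $\Sigma\subset\R^d$ be the image of $t\mapsto(a_j\cdot t)_j$. This map sends
normalized Lebesgue measure on $[-r,r]^m$ to a measure on $\Sigma$ with density
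$O(r^{-\dim\Sigma})$, supported within $O(r)$ of the origin. By independence,
every non-trivial relation $\sum c_ja_j=0$ has $\sum c_j\ne0$. Hence there is at
most one such relation up to scalars. If there is none, or if it involves only
one row, then $\Sigma$ is $\R^d$ or a coordinate hyperplane. In that case
$T_A^*(f_1,\dots,f_d)\lesssim\prod\M f_j$ almost everywhere, so
$\lambda\lesssim\prod\delta_j$ and we are done.

Otherwise no row is zero, and after relabelling
\[
\Sigma=\{s\in\R^d:c_1s_1+\dots+c_ks_k=0\},
\]
where $2\le k\le d$, all $c_j\ne0$, and $\sum c_j=1$. List the positive $c_j$
first, so that the partial sums $\gamma_j:=c_1+\dots+c_j$ are positive. For
$s\in\Sigma$ put $v_j:=x+s_j$, and for $j\le k$ put
$w_j:=\gamma_j^{-1}\sum_{i\le j}c_iv_i$. Then $w_1=v_1$, $w_k=x$, and
\[
w_{j-1}=\alpha_jv_j+\beta_jw_j,\qquad
\alpha_j:=-\frac{c_j}{\gamma_{j-1}},\quad
\beta_j:=\frac{\gamma_j}{\gamma_{j-1}}\qquad(2\le j\le k).
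\]
The numbers $\alpha_j,\beta_j$ are non-zero and have sum $1$. Let $B^{(j)}$
denote the operators with these slopes. For a collection $\cQ$ set
\[
F_1^\cQ:=f_1,\qquad F_j^\cQ:=B^{(j)}_\cQ(F_{j-1}^\cQ,f_j)\quad(2\le j\le k).
\]

Given $x\in G'$, choose $r$ with $T_{A,r}(f_1,\dots,f_d)(x)>\lambda$. All the
points $v_j,w_j$ arising in this average lie in one interval $Q$ from one of the
grids, with $|Q|$ comparable to $r$. Since $a_j\ne0$ and $x\in Q$,
\begin{equation}\label{density}
\lambda\lesssim\av{f_j}Q\le\delta_j\qquad(1\le j\le d).
\end{equation}
Using $v_2,\dots,v_d$ as the variables of integration, we also find that
$\lambda\lesssim F_k^{\{Q\}}(x)\prod_{j>k}\delta_j$.

There are three grids, each countable, and $F_k^\cQ$ increases with $\cQ$. So
there is a collection $\cQ$ of intervals obeying \eqref{density} such that
$\lambda\lesssim F_k^\cQ\prod_{j>k}\delta_j$ on a set of measure at least
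$|G|/7$. By \eqref{density},
$|\Omega(\cQ)|\lesssim\lambda^{-1}\min_j\|f_j\|_1\le\lambda^{-1}|G|$. Applying
Theorem \ref{dyadic} $k-1$ times, we obtain
\[
\lambda|G|\lesssim L^{5(d-1)}
\Big(\|f_1\|_1\prod_{j=2}^d\delta_j+e^{-L}\lambda^{-1}|G|\Big).
\]
Take $L$ to be a large constant multiple of $\log(2/\lambda)$. The last term is
then absorbed by the left side, and the theorem follows.
\end{proof}

\section{Overview of the dyadic estimate}\label{overview-sec}

Our remaining task is Theorem \ref{dyadic}. From now on $\alpha$, $\beta$ and the
grid are fixed, and implied constants depend only on $\alpha$ and $\beta$.

\begin{definition}[Depth]
The \emph{depth} of a collection $\cQ$ is $\|\sum_{Q\in\cQ}1_Q\|_\infty$.
\end{definition}

\begin{proposition}[Bounded depth]\label{few}
In the setting of Theorem \ref{dyadic}, suppose that $\cQ$ has depth at most
$e^p$, where $p\ge1$ is an integer. Then
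\[
\int B_\cQ(f,g)\lesssim\delta p^5\int f+e^{-p}|\Omega(\cQ)|.
\]
\end{proposition}

\begin{proposition}[Depth reduction]\label{reduce}
Let $f,g:\R\to[0,1]$, let $K\ge3$ and $0<\eta<1/2$, and let $\cQ$ be a collection
of depth at most $K$. Then there is $\cQ'\subset\cQ$ of depth at most
$\eta^{-41}$ such that
\[
\int B_\cQ(f,g)\le\int B_{\cQ'}(f,g)+C\eta(\log K)^{1/2}|\Omega(\cQ)|.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{dyadic} assuming Propositions \ref{few} and
\ref{reduce}]
Put $K_j:=e^{41jL}$. As $\cQ$ is finite, its depth is at most $K_J$ for some
$J\ge3$. For $j=J-1,\dots,2$ in turn, apply Proposition \ref{reduce} with
$K=K_{j+1}$ and $\eta=e^{-jL}$. This produces a subcollection of depth at most
$e^{82L}$, at a total cost of
\[
\lesssim\sum_{j\ge2}e^{-jL}(jL)^{1/2}|\Omega(\cQ)|\lesssim e^{-L}|\Omega(\cQ)|.
\]
Now apply Proposition \ref{few} with $p=\lceil82L\rceil$.
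\end{proof}

Both propositions rest on one observation. If $f$ is a convolution, then
$B_\cQ(f,g)$ is dominated by a superposition of \emph{linear} dyadic maximal
functions. Moreover, the adjoint of $f\mapsto B_Q(f,g)$ takes values in
convolutions, and a product of convolutions is a superposition of convolutions.
So the moments of the adjoint of the linearized maximal operator can be estimated
by testing on convolutions alone.

Several ingredients are borrowed. The stability of dual functions under products
is central to the transference arguments of Green and Tao \cite{GT} and Gowers
\cite{Go}, and the identity \eqref{product} below is the one behind the sifting
of Kelley and Meka \cite{KM}. Ordering the factors of a moment and summing out
the last one is the method of Khas'minskii's lemma \cite{Kh}. The extra variable
in \eqref{lift} was suggested by the triangular form of bilinear operators, as in
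\cite{KTZ}. The decomposition in Section \ref{depth-sec} is an energy argument in
the style of Frieze and Kannan \cite{FK}, and playing a logarithmic loss against
a power gain is familiar from \cite{Bo} and \cite{La}.

\section{Testing on convolutions}\label{test-sec}

Let $h$ and $\gamma$ be bounded functions on a dyadic interval $Q$, extended by
zero. Define the \emph{dual function}
\[
D_Q(h,\gamma):=\frac{1}{|\alpha\beta||Q|}\,h(\cdot/\beta)*\gamma(\cdot/\alpha).
\]
It is supported in $\kappa Q$, and a change of variables gives
\begin{equation}\label{dual}
\int h\,B_Q(f,\gamma)=\int f\,D_Q(h,\gamma).
\end{equation}
For a collection $\cQ$ and $P\in\cQ$ we write
\[
\cQ(P):=\{Q\in\cQ:\ |Q|\le|P|,\ \kappa Q\cap\kappa P\ne\emptyset\}.
\]
All intervals in $\cQ(P)$ lie in $3\kappa P$.

The two factors of a convolution will always be called $\omega$ and $\phi$. For
$y\in\R$ we put
\[
\omega^y(w):=\omega(\beta w-y),\qquad\phi_y(v):=\phi(\alpha v+y).
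\]
Since $(\omega*\phi)(\alpha v+\beta w)=\int\omega^y(w)\phi_y(v)\,dy$, we have
\begin{equation}\label{lift}
B_Q(\omega*\phi,g)(w)=1_Q(w)\int\omega^y(w)\,\av{g\phi_y}Q\,dy.
\end{equation}

We need two standard maximal estimates. For a collection $\cR$ let
$\M_\cR F:=\max_{Q\in\cR}\av{|F|}Q1_Q$. The first estimate is the
Fefferman--Stein inequality \cite{FS}: for any weight $\mu\ge0$,
\begin{equation}\label{FS}
\int(\M_\cR F)^s\mu\le\frac8{s-1}\int|F|^s\,\M_\cR\mu\qquad(1<s\le2).
\end{equation}
Indeed, summing over the maximal $Q\in\cR$ with $\av{|F|}Q>t$ gives
\[
\int_{\{\M_\cR F>t\}}\mu\le\frac2t\int_{\{|F|>t/2\}}|F|\,\M_\cR\mu,
\]
and one integrates this against $st^{s-1}dt$. For the second estimate, let
$0\le\omega\le1$, let $J$ be an interval, and let $N\ge1$. Integrating the weak
type inequality for $\M$ over the heights between $e^{-N}$ and $1$ gives
\begin{equation}\label{LlogL}
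W(\omega,J):=\sup_{z\in\R}\int_J\M\omega(v-z)\,dv
\lesssim N\|\omega\|_1+e^{-N}|J|.
\end{equation}

The next lemma is where the factor $\delta$ is gained.

\begin{lemma}[Testing inequality]\label{test}
Let $\cR$ be a collection of intervals contained in an interval $J$. Let
$0\le g\le1$, with $\av gQ\le\delta$ for all $Q\in\cR$. Then for
$0\le\omega\le1$, $1<s\le2$ and $\phi\in L^s(\R)$,
\[
\iint\omega^y(w)\,\M_\cR(g\phi_y)(w)^s\,dw\,dy
\lesssim\frac{\delta}{s-1}\,\|\phi\|_s^s\,W(\omega,J).
\]
\end{lemma}

\begin{proof}
By \eqref{FS} and $g^s\le g$, the left side is at most
\begin{equation}\label{afterFS}
\frac8{s-1}\iint g(v)\,|\phi(\alpha v+y)|^s\,\M_\cR\omega^y(v)\,dy\,dv.
\end{equation}
For fixed $v$ substitute $z=\alpha v+y$. If $v\in Q$, then
\[
\av{\omega^y}Q=\frac1{|Q|}\int_Q\omega(\alpha v+\beta w-z)\,dw
\le\frac{\kappa}{|\beta|}\av{\omega(\cdot-z)}{\kappa Q}.
\]
Thus $\M_\cR\omega^y(v)\lesssim H_z(v)$, where
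$H_z:=\max_{Q\in\cR}\av{\omega(\cdot-z)}{\kappa Q}1_Q$. Now fix $z$. Each set
$\{H_z>t\}$ with $t>0$ is a disjoint union of intervals of $\cR$, and so
\[
\int gH_z\le\delta\int H_z\le\delta\int_J\M\omega(v-z)\,dv\le\delta W(\omega,J).
\]
Inserting this in \eqref{afterFS} and integrating in $z$ proves the lemma.
\end{proof}

\section{Proof of Proposition \ref{few}}\label{moment-sec}

Write $\Omega=\Omega(\cQ)$. Since $B_\cQ(f,g)\le\delta1_\Omega$, we may assume
that $\delta\ge e^{-p}$.

\begin{definition}[Atoms]
An \emph{atom at} $P$ is a function $D_P(h,\gamma)$ with $0\le h,\gamma\le1$.
Equivalently, it is a function $(|\alpha\beta||P|)^{-1}\omega*\phi$ with
$0\le\omega\le1_P(\cdot/\beta)$ and $0\le\phi\le1_P(\cdot/\alpha)$.
\end{definition}

\begin{lemma}[Products of atoms]\label{atoms}
If $|Q_1|\ge\dots\ge|Q_j|$ and $u_i$ is an atom at $Q_i$, then $u_1\cdots u_j$ is
an integral of atoms at $Q_j$ against a positive measure of mass at most
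$(2/|\alpha|)^{j-1}$.
\end{lemma}

\begin{proof}
By induction it suffices to treat $j=2$. We have
\begin{equation}\label{product}
(\omega_1*\phi_1)(\omega_2*\phi_2)
=\int\big(\omega_1(\cdot+t)\,\omega_2\big)*\big(\phi_1(\cdot-t)\,\phi_2\big)\,dt.
\end{equation}
After division by $|\alpha\beta||Q_2|$, the integrand is an atom at $Q_2$. It
vanishes unless $t$ lies in an interval of length
$|\beta|(|Q_1|+|Q_2|)\le2|\beta||Q_1|$. Dividing also by $|\alpha\beta||Q_1|$
gives the claim.
\end{proof}

\begin{lemma}[Estimate for one atom]\label{oneatom}
If $u$ is an atom at $P\in\cQ$ and $N\ge1$, then
\[
\int B_{\cQ(P)}(u,g)\lesssim\delta N^2\int u+Ne^{-N}|P|.
\]
\end{lemma}

\begin{proof}
Write $u=(|\alpha\beta||P|)^{-1}\omega*\phi$ and $s:=1+1/N$. By \eqref{lift},
\[
\int B_{\cQ(P)}(\omega*\phi,g)\le
\iint\omega^y(w)\,\M_{\cQ(P)}(g\phi_y)(w)\,dw\,dy.
\]
The integrand vanishes unless $w\in3\kappa P$. We use the inequality
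$t\le e^{-N}+et^s$ for $t\ge0$, then Lemma \ref{test} and \eqref{LlogL}. Since
$\phi^s\le\phi$, the right side is
\[
\lesssim e^{-N}|P|\,\|\omega\|_1
+\delta N\|\phi\|_1\big(N\|\omega\|_1+e^{-N}|P|\big).
\]
Now divide by $|\alpha\beta||P|$, and note that
$\|\omega\|_1\|\phi\|_1=|\alpha\beta||P|\int u$ and
$\|\omega\|_1,\|\phi\|_1\lesssim|P|$.
\end{proof}

Choose pairwise disjoint measurable sets $G_Q\subset Q$ such that
$B_\cQ(f,g)=\sum_Q1_{G_Q}B_Q(f,g)$. Put $u_Q:=D_Q(1_{G_Q},g)$ and
$U:=\sum_{Q\in\cQ}u_Q$. Each $u_Q$ is an atom at $Q$, and \eqref{dual} gives
\[
\int B_\cQ(f,g)=\int fU.
\]
We estimate $\int U^p$ through the ordered sums
\[
\Lambda_j:=\sum_{\substack{Q_1,\dots,Q_j\in\cQ\\|Q_1|\ge\dots\ge|Q_j|}}
\int u_{Q_1}\cdots u_{Q_j}.
\]
Clearly $\int U^p\le p!\,\Lambda_p$, and
$\Lambda_1=\sum_Q|G_Q|\av gQ\le\delta|\Omega|$.

A term of $\Lambda_j$ vanishes unless $Q_{i+1}\in\cQ(Q_i)$ for all $i<j$. Call
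such a tuple a \emph{chain}. The depth hypothesis gives
$\sum_{Q\in\cQ}|Q|\le e^p|\Omega|$ and $\sum_{Q\in\cQ(P)}|Q|\le3\kappa e^p|P|$.
Hence
\begin{equation}\label{chains}
\sum_{\text{chains}}|Q_j|\le(3\kappa e^p)^j|\Omega|.
\end{equation}
If $u$ is an atom at $P$, then \eqref{dual} and the disjointness of the $G_Q$
give
\[
\sum_{Q\in\cQ:\,|Q|\le|P|}\int u\,u_Q=\sum_{Q\in\cQ(P)}\int_{G_Q}B_Q(u,g)
\le\int B_{\cQ(P)}(u,g).
\]
For each chain $(Q_1,\dots,Q_j)$, expand $u_{Q_1}\cdots u_{Q_j}$ into atoms at
$Q_j$ by Lemma \ref{atoms}. Apply the last inequality and Lemma \ref{oneatom} to
each of these atoms, and sum over the chains using \eqref{chains}. The result is
\[
\Lambda_{j+1}\le C\delta N^2\Lambda_j+Ne^{-N}(Ce^p)^j|\Omega|.
\]
Take $N$ to be a large constant multiple of $p^2$. For $j<p$, the last term is
then at most $e^{-p^2}|\Omega|\le\delta^{j+1}|\Omega|$. By induction,
$\Lambda_j\le(C'\delta p^4)^j|\Omega|$ for $j\le p$. Consequently
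\[
\int U^p\le\Theta^p|\Omega|,\qquad\Theta:=C'\delta p^5.
\]
Since $0\le f\le1$, we have $fU\le e^2\Theta f+(e^2\Theta)^{1-p}U^p$ pointwise.
Therefore
\[
\int fU\le e^2\Theta\int f+\Theta e^{2-2p}|\Omega|
\lesssim\delta p^5\int f+e^{-p}|\Omega|.
\]
This proves Proposition \ref{few}. \qed

\section{Proof of Proposition \ref{reduce}}\label{depth-sec}

The maximal intervals of $\cQ$ can be treated separately. So we assume that there
is only one, $Q_0=\Omega(\cQ)$. Let $\cT$ consist of all dyadic subintervals of
$Q_0$ that are at least as long as the shortest interval of $\cQ$. Set
\[
\sigma:=\eta^9.
\]
On each $Q\in\cT$ we shall split $g$ into a structured part and a part $g_Q$ with
small Fourier coefficients.

Start with $\tilde g:=g1_{Q_0}$, and visit the intervals $Q\in\cT$ in order of
non-increasing length. At $Q$, proceed as follows.
\begin{itemize}
\item If there are a half $I$ of $Q$ and a frequency $\xi\in\R$ with
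$|\av{\tilde ge_{-\xi}}I|>\sigma$, let $\theta$ be this mean divided by its
modulus. Replace $\tilde g$ by $\tilde g-\sigma\theta e_\xi1_I$, and repeat. We
call $(I,\xi,\theta)$ a \emph{step made at $Q$}.
\item If there is no such pair, let $g_Q$ be the current restriction of
$\tilde g$ to $Q$, and move to the next interval.
\end{itemize}
A step lowers $\int_I|\tilde g|^2$ by at least $\sigma^2|I|$. So the procedure
terminates, and
\begin{equation}\label{steps}
\sum_{\text{steps}}|I|\le\sigma^{-2}|Q_0|=\eta^{-18}|Q_0|.
\end{equation}
Steps are always counted with multiplicity. Let $\nu(Q)$ be the number of steps
made at intervals containing $Q$. By construction,
\begin{gather}
|\av{g_Qe_\xi}I|\le\sigma
\quad\text{for all $\xi\in\R$ and both halves $I$ of $Q$},\label{flat}\\
|g_Q-g_P|\le\sigma(\nu(Q)-\nu(P))
\quad\text{on $Q$, whenever $Q\subset P$}.\label{slow}
\end{gather}

Next we remove some exceptional intervals. By \eqref{steps} and Chebyshev's
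inequality, the intervals with $\nu(Q)>\eta^{-19}$ cover a set of measure at most
$2\eta|Q_0|$. Also, if the halves $I,I'$ of $Q$ belong to $\cT$, then
\[
\int_I|g_I|^2+\int_{I'}|g_{I'}|^2\le\int_Q|g_Q|^2.
\]
Hence $\sum\int_Q|g_Q|^2\le|Q_0|$ for every disjoint subfamily of $\cT$, and the
intervals with $\av{|g_Q|^2}Q>\eta^{-1}$ cover a set of measure at most
$\eta|Q_0|$. Since $B_Q(f,g)\le1_Q$, deleting both kinds of interval from $\cQ$
lowers $\int B_\cQ(f,g)$ by at most $3\eta|Q_0|$. We may thus assume that
\begin{equation}\label{good}
\nu(Q)\le\eta^{-19}\quad\text{and}\quad\av{|g_Q|^2}Q\le\eta^{-1}
\qquad\text{for all }Q\in\cQ.
\end{equation}

The functions $g_Q$ are controlled by the following lemma, whose proof is
postponed to Section \ref{uniform-sec}.

\begin{lemma}[Uniform part]\label{uniform}
The function $Y:=\max_{Q\in\cQ}|B_Q(f,g_Q)|$ satisfies
\[
\int Y\lesssim\eta(\log K)^{1/2}|Q_0|.
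\]
\end{lemma}

The structured parts $g-g_Q$ lead to linear averages, and these change only at a
few intervals. The proof below compares them with a martingale by a square
function of the kind introduced in \cite{JKRW}.

\begin{lemma}[Jumps of linear averages]\label{jumps}
Let $I$ be dyadic, let $|\psi|\le1_{\kappa I}$, and let $0<\tau<1$. There is a
family $\cS$ of dyadic subintervals of $I$, with
$\sum_{R\in\cS}|R|\lesssim\tau^{-2}|I|$, which has the following property. If
$Q\subset Q'\subset I$ are dyadic and no $R\in\cS$ satisfies
$Q\subset R\subset Q'$, then
\[
|B_Q(\psi,1)-B_{Q'}(\psi,1)|\le4\tau\quad\text{on }Q.
\]
\end{lemma}

\begin{proof}
Put $\osc_Q\psi:=\sup_{w\in Q}|B_Q(\psi,1)(w)-\av\psi Q|$. Both terms here are
means of $\psi$ over subintervals of $\kappa Q$ of length comparable to $|Q|$. We
claim that
\begin{equation}\label{square}
\sum_{Q\text{ dyadic}}|Q|(\osc_Q\psi)^2\lesssim\|\psi\|_2^2.
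\end{equation}
Let $\psi_j$ be the Fourier projection of $\psi$ to $2^{-j}\le|\xi|<2^{1-j}$, and
let $\Psi_j$ be its primitive in $L^2$. Then
$\|\psi_j'\|_2\lesssim2^{-j}\|\psi_j\|_2$ and
$\|\Psi_j\|_2\lesssim2^j\|\psi_j\|_2$. Let $|Q|=2^k$. For $k\le j$ we use
$\osc_Q\psi_j\le\int_{\kappa Q}|\psi_j'|$. For $k>j$ we use
\[
(\osc_Q\psi_j)^2\lesssim2^{-2k}\sup_{\kappa Q}|\Psi_j|^2
\lesssim2^{-2k}\int_{\kappa Q}\big(2^{-k}|\Psi_j|^2+|\Psi_j\psi_j|\big).
\]
In both cases, Cauchy--Schwarz gives
\[
\sum_{|Q|=2^k}|Q|(\osc_Q\psi_j)^2\lesssim2^{-|j-k|}\|\psi_j\|_2^2.
\]
The triangle inequality in $j$ and Young's inequality on $\Z$ now give
\eqref{square}.

Define stopping intervals by starting from $I$ and, given a stopping interval
$R$, selecting the maximal dyadic $R'\subset R$ with
$|\av\psi{R'}-\av\psi R|>\tau$. The increments of the dyadic martingale between
successive generations are orthogonal. So the stopping intervals have total
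length at most $|I|+\tau^{-2}\|\psi\|_2^2$.

Let $\cS$ consist of the stopping intervals and all dyadic $Q\subset I$ with
$\osc_Q\psi>\tau$. By \eqref{square} its total length is $O(\tau^{-2}|I|)$. If
$Q,Q'$ are as in the statement, they have the same smallest stopping ancestor
$R$. Then $B_Q(\psi,1)$ and $B_{Q'}(\psi,1)$ are both within $2\tau$ of
$\av\psi R$ on $Q$.
\end{proof}

For each step $(I,\xi,\theta)$ put $\psi:=fe_{\xi/\alpha}1_{\kappa I}$. Then
\begin{equation}\label{modulate}
B_Q(f,e_\xi)=e_{-\beta\xi/\alpha}\,B_Q(\psi,1)\qquad\text{for all }Q\subset I.
\end{equation}
Apply Lemma \ref{jumps} to $I$ and $\psi$ with $\tau:=\eta^{11}$. Let $\cS$ be
the union of the resulting families over all steps, together with $Q_0$ and all
intervals at which a step was made. By \eqref{steps},
\[
\sum_{R\in\cS}|R|\lesssim\eta^{-40}|Q_0|.
\]

We assign to each $Q\in\cQ$ an interval $Q^*\in\cQ$ containing it. If $Q\in\cS$,
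put $Q^*:=Q$. Otherwise let $R$ be the smallest interval of $\cS$ containing $Q$,
and let $Q^*$ be the largest interval of $\cQ$ with $Q\subset Q^*\subsetneq R$.
The distinct intervals $Q^*$ arising in this way from one $R$ are disjoint. Thus
$\cQ^*:=\{Q^*:Q\in\cQ\}$ has total length $O(\eta^{-40}|Q_0|)$.

Suppose that $Q\notin\cS$. Then no interval of $\cS$ lies between $Q$ and $Q^*$,
these two included. So $g-g_Q$ and $g-g_{Q^*}$ are restrictions of the same sum
of $\nu(Q)$ terms $\sigma\theta e_\xi1_I$, and each such $I$ either contains
$Q^*$ or is disjoint from it. By \eqref{modulate}, Lemma \ref{jumps} and
\eqref{good},
\[
|B_Q(f,g-g_Q)-B_{Q^*}(f,g-g_{Q^*})|\le4\tau\sigma\nu(Q)\le4\eta
\quad\text{on }Q.
\]
It follows that
\[
B_\cQ(f,g)\le B_{\cQ^*}(f,g)+2Y+4\eta1_{Q_0}.
\]

Finally, let $\cQ'$ consist of those intervals of $\cQ^*$ that are contained in
at most $\eta^{-41}$ intervals of $\cQ^*$. Its depth is at most $\eta^{-41}$. By
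Chebyshev's inequality, the other intervals of $\cQ^*$ cover a set of measure
$O(\eta|Q_0|)$. Hence $\int B_{\cQ^*}(f,g)\le\int B_{\cQ'}(f,g)+O(\eta|Q_0|)$.
Together with Lemma \ref{uniform}, this proves Proposition \ref{reduce}. \qed

\section{Proof of Lemma \ref{uniform}}\label{uniform-sec}

We again pass to the adjoint, but now only the second moment is needed. Choose
pairwise disjoint measurable sets $G_Q\subset Q$ and functions $h_Q$ with
$|h_Q|=1_{G_Q}$ such that $Y=\sum_{Q\in\cQ}h_QB_Q(f,g_Q)$. Put
$u_Q:=D_Q(h_Q,g_Q)$ and $U:=\sum_{Q\in\cQ}u_Q$. As $U$ is supported in
$\kappa Q_0$, \eqref{dual} gives
\[
\Big(\int Y\Big)^2=\Big(\int fU\Big)^2\lesssim|Q_0|\,\|U\|_2^2
\le2|Q_0|\sum_{P\in\cQ}\ \sum_{Q\in\cQ(P)}\Big|\int\overline{u_P}\,u_Q\Big|.
\]
Set $V_P:=|G_P|\log K+|P|/K$. The $G_P$ are disjoint and $\cQ$ has depth at most
$K$, so $\sum_PV_P\lesssim|Q_0|\log K$. It therefore suffices to prove that
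\begin{equation}\label{oneP}
\sum_{Q\in\cQ(P)}\Big|\int\overline{u_P}\,u_Q\Big|\lesssim\eta^2V_P
\qquad\text{for each }P\in\cQ.
\end{equation}

Fix $P$, and put $\omega:=1_{G_P}(\cdot/\beta)$,
$\phi:=\overline{g_P}(\cdot/\alpha)$ and $W:=W(\omega,3\kappa P)$. From
\eqref{good}, and from \eqref{LlogL} with $N=\log K$, we have
\begin{equation}\label{sizes}
\|\phi\|_2^2\lesssim\eta^{-1}|P|,\qquad\|\omega\|_1\lesssim V_P,\qquad
W\lesssim V_P.
\end{equation}
Define
\[
X_y(w):=\max_{Q\in\cQ(P)}|\av{g_Q\phi_y}Q|\,1_Q(w).
\]
By \eqref{dual}, \eqref{lift} and the disjointness of the $G_Q$, the left side of
\eqref{oneP} is
\[
\lesssim\frac1{|P|}\iint\omega^yX_y\,dw\,dy
\le\frac1{|P|}\big(3\kappa|P|\,\|\omega\|_1\big)^{1/2}
\Big(\iint\omega^yX_y^2\,dw\,dy\Big)^{1/2}.
\]
In view of \eqref{sizes}, the estimate \eqref{oneP} follows from
\begin{equation}\label{goal}
\iint\omega^yX_y^2\,dw\,dy\lesssim\eta^5\|\phi\|_2^2\,W.
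\end{equation}

To prove \eqref{goal}, we divide the intervals into layers on which $g_Q$ is
almost independent of $Q$. For integers $0\le i\le\eta^{-13}$ let
\[
\cT_i:=\{Q\in\cT:\ Q\subset3\kappa P,\ \ i\eta^{-6}\le\nu(Q)<(i+1)\eta^{-6}\}.
\]
By \eqref{good}, these layers cover $\cQ(P)$. Since $\nu$ is monotone, a dyadic
interval lying between two members of $\cT_i$ also belongs to $\cT_i$.

Call $I$ a \emph{leaf} of $\cT_i$ if it is a half of a member of $\cT_i$ but is
not itself a member. By the last observation, no leaf contains a member. Hence
the leaves are pairwise disjoint, and every member of $\cT_i$ is a union of
leaves. Define $\gamma_i$ on each leaf $I$ to be $g_{\hat I}$, where $\hat I$ is
the parent of $I$. By \eqref{flat} and \eqref{slow},
\begin{gather}
|\av{\gamma_ie_\xi}I|\le\sigma
\quad\text{for every leaf $I$ and every $\xi\in\R$},\label{leaf}\\
|g_Q-\gamma_i|\le\sigma\eta^{-6}=\eta^3
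\quad\text{on $Q$, for every }Q\in\cT_i.\notag
\end{gather}
Let $F_{i,y}:=\sum_I\av{\gamma_i\phi_y}I1_I$, the sum being over the leaves of
$\cT_i$. For $Q\in\cT_i$ we have $\av{\gamma_i\phi_y}Q=\av{F_{i,y}}Q$. Therefore
\[
X_y^2\le2\eta^6(\M_{\cQ(P)}\phi_y)^2+2\sum_i(\M_{\cT_i}F_{i,y})^2.
\]
Lemma \ref{test}, with $g=1$, $\delta=1$ and $s=2$, shows that the first term
contributes $O(\eta^6\|\phi\|_2^2W)$ to \eqref{goal}. There are $O(\eta^{-13})$
layers, and $\eta^{-13}\sigma^2=\eta^5$. So it is enough to show, for each $i$,
that
\begin{equation}\label{layer}
\iint\omega^y(\M_{\cT_i}F_{i,y})^2\,dw\,dy\lesssim\sigma^2\|\phi\|_2^2\,W.
\end{equation}

On a leaf $I$, the function $\M_{\cT_i}\omega^y$ takes the constant value
\[
\mu_I(y):=\max\{\av{\omega^y}Q:\ I\subset Q\in\cT_i\}.
\]
By \eqref{FS}, the left side of \eqref{layer} is
\begin{equation}\label{leafsum}
\lesssim\sum_I|I|\int|\av{\gamma_i\phi_y}I|^2\,\mu_I(y)\,dy.
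\end{equation}
Fix a leaf $I$, and partition $\R$ into intervals $J$ of length $|I|$. The
intervals $J^*:=\{y+\alpha v:y\in J,\ v\in I\}$ have bounded overlap.

The function $y\mapsto\av{\gamma_i\phi_y}I$ is obtained from $\phi$ by the
Fourier multiplier with symbol $\av{\gamma_ie_{\alpha\xi}}I$. Its values on $J$
depend only on $\phi1_{J^*}$. So \eqref{leaf} and Plancherel's theorem give
\begin{equation}\label{plancherel}
\int_J|\av{\gamma_i\phi_y}I|^2\,dy\le\sigma^2\int_{J^*}|\phi(z)|^2\,dz.
\end{equation}
Now let $y\in J$ and $v\in I$, and let $z=y'+\alpha v'$ with $y'\in J$ and
$v'\in I$. If $w\in Q\supset I$, then $\alpha+\beta=1$ gives
\[
|(\beta w-y)-(v-z)|=|\beta(w-v)+\alpha(v'-v)+(y'-y)|\le(\kappa+1)|Q|.
\]
Thus $\av{\omega^y}Q$ is the mean of $\omega$ over an interval of length
$|\beta||Q|$ lying within $O(|Q|)$ of $v-z$. It follows that
$\mu_I(y)\lesssim\M\omega(v-z)$ for all such $y,v,z$. Combining this with
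\eqref{plancherel}, we get
\[
|I|\int_J|\av{\gamma_i\phi_y}I|^2\mu_I(y)\,dy
\lesssim\sigma^2\int_{J^*}|\phi(z)|^2\int_I\M\omega(v-z)\,dv\,dz.
\]
Sum over $J$, and then over the leaves $I$, which are disjoint subsets of
$3\kappa P$. This bounds \eqref{leafsum} by $O(\sigma^2\|\phi\|_2^2W)$, which is
\eqref{layer}. Lemma \ref{uniform} is proved, and with it Theorems \ref{dyadic},
\ref{endpoint} and \ref{main}. \qed

\section{Appendix: necessity of the rank conditions}\label{sharp-sec}

The following argument extends Christ's obstruction for irrational slopes
\cite{Ch} to general matrices.

\begin{proof}[Proof of Theorem \ref{sharp}]
We may assume that $q<\infty$. Fix a non-empty $I$ and an independent
$I_0\subset I$ with $|I_0|=\rho(I)$. For $i\in I$ write
\[
a_i=\sum_{j\in I_0}b_{ij}a_j,\qquad\sum_{j\in I_0}b_{ij}=1.
\]
These equations determine the $b_{ij}$ uniquely, and they are unchanged if $a_1$
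is subtracted from every row. Hence $b_{ij}\in\K$. The points
$y_i:=x+a_i\cdot t$ satisfy $y_i=\sum_jb_{ij}y_j$ for $i\in I$. Let $J$ be a
bounded interval containing $y_1,\dots,y_{n-1}$ whenever $x\in[0,1]$ and
$t\in[-1,1]^m$.

Let $\Gamma_D\subset\K$ be the additive group generated by all products of at
most $D$ of the $b_{ij}$, including the empty product. It is free abelian. Choose
a basis $\Xi_D$, and let $N_D:=|\Xi_D|\ge1$. The sequence $N_D$ is non-decreasing
and grows at most polynomially, so $\liminf N_{D+1}/N_D=1$. For $R>0$ and
$0<\eps<1/2$ put
\[
E_D(\eps):=\{y\in J:\ \dist(R\xi y,\Z)\le\eps\text{ for all }\xi\in\Xi_D\}.
\]
Each $b_{ij}\xi$ with $\xi\in\Xi_D$ is an integer combination of $\Xi_{D+1}$. So
there is $0<c_D<1$, independent of $R$ and $\eps$, with the following property.
If $x\in[0,1]$, $t\in[-1,1]^m$ and $y_j\in E_{D+1}(c_D\eps)$ for all $j\in I_0$,
then $y_i\in E_D(\eps)$ for all $i\in I$. Take $f_i:=1_{E_D(\eps)}$ for $i\in I$,
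and $f_i:=1_J$ otherwise.

The vectors $\xi a_j$, with $\xi\in\Xi_{D+1}$ and $j\in I_0$, are linearly
independent over $\Z$. Indeed, a relation would give $\sum_j\gamma_ja_j=0$ with
$\gamma_j\in\K$ not all zero. Since $I_0$ is independent, $\sum\gamma_j\ne0$. But
then $a_1=-\sum\gamma_j(a_j-a_1)/\sum\gamma_j$ lies in $\K^m$, contrary to the
hypothesis.

Fix $x\in[0,1]$ and let $t$ be uniformly distributed on $[-1,1]^m$. By Weyl's
criterion, the point $(R\xi y_j)_{\xi\in\Xi_{D+1},\,j\in I_0}$ becomes
equidistributed modulo $1$ as $R\to\infty$. Thus
\[
\liminf_{R\to\infty}T_{A,1}(f_1,\dots,f_{n-1})(x)\ge(2c_D\eps)^{\rho(I)N_{D+1}}.
\]
Similarly, $|E_D(\eps)|\to|J|(2\eps)^{N_D}$. Fatou's lemma and the assumed bound
give
\[
\eps^{\rho(I)N_{D+1}}\le C_D\,\eps^{N_D\sum_{i\in I}1/p_i}.
\]
Letting $\eps\to0$, we obtain $\sum_{i\in I}1/p_i\le\rho(I)N_{D+1}/N_D$. Taking
the lower limit as $D\to\infty$ completes the proof.
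\end{proof}

\end{document}
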